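\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}

\title{Convex programs with many functional constraints need\\
about $\sqrt n$ evaluations per constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

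\begin{document}
\maketitle

\begin{abstract}
We study convex programs with $n$ variables and $M$ functional constraints, where one oracle inquiry returns the value and a subgradient of a single function. At high accuracy, the best known methods evaluate every constraint on the order of $n$ times. We show that about $\sqrt n$ evaluations per constraint are sufficient and necessary. We give a randomized constraint generation method that finds an $\eps$-optimal point, violating no constraint by more than $\eps$, with
$O(M\sqrt n\,\log^3 n\,\log(n/\eps))+\poly(n,\log(1/\eps))$
inquiries. It runs in polynomial time and needs no smoothness, barrier function, or constraint qualification. Conversely, for $\eps\le n^{-3}$, every randomized method needs $Mn^{-o(1)}\min\{\sqrt n\log(1/\eps),n\}$ inquiries, even if it can project onto individual constraint sets. Together with Clarkson's method, these results determine the high-accuracy oracle complexity, up to a factor $n^{o(1)}$, whenever $M$ exceeds a fixed polynomial in $n$ and $\log(1/\eps)$.
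\end{abstract}

\section{Introduction}

Our subject is the convex program
\begin{equation}\label{eq:p}
f^*=\min_{x\in X} f_0(x),\quad\text{s.t. } f_j(x)\le 0,\ j=1,\ldots,M,
\end{equation}
where $X\subset\RR^n$ is a simple convex set and $M$ is much larger than $n$. An \emph{inquiry} $(j,x)$ returns $f_j(x)$ and a subgradient of $f_j$ at $x$. A point $x\in X$ is an \emph{$\eps$-solution} if $f_0(x)\le f^*+\eps$ and $f_j(x)\le\eps$ for every $j\ge1$.

Xu \cite{xu} designed a method for this setting that inquires one constraint per iteration, because reading all of them is expensive. The underlying question is how many inquiries are needed in total. We answer it when $M$ is large and the accuracy is high. Each constraint has to be evaluated about $\sqrt n\log(1/\eps)$ times on average, until this number reaches $n$.

Our method keeps a working set of constraints. It computes a few test points from that set, evaluates all constraints at those points, and adds the violated ones. The gain comes from the choice of test points.

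To describe the method, let $d=n+1$, $w=(x,z)\in\RR^d$, and $\mu=\eps/400$. Fix $x^1\in X$, put $y^1=(x^1,4)$, and define
\begin{equation}\label{eq:lift}
\begin{gathered}
Y=\{w:\dist(x,X)\le z\le5\},\qquad K_j=\{w:f_j(x)\le z\},\\
F(w)=f_0(x)+\tfrac{10}{\eps}z+\mu\|w-y^1\|^2 .
\end{gathered}
\end{equation}
We minimize $F$ over $Y\cap K_1\cap\cdots\cap K_M$. The state consists of a working set $\cW\subseteq[M]$, a level $\gamma$, a point $y$, an invertible matrix $A$, and a weight $\beta>0$. In the \emph{local coordinates} $w=y+Au$, the current relaxation $P$ and the objective become $Q$ and $\varphi$:
\[
P=\{w\in Y:F(w)\le\gamma\}\cap\bigcap_{j\in\cW}K_j,\qquad
Q=A^{-1}(P-y),\qquad \varphi(u)=\beta\big(F(y+Au)-F(y)\big).
\]
For $g\in\RR^d$ let
\begin{equation}\label{eq:h}
h(g)=\max_{u\in Q}\{\ip gu-\varphi(u)\},
\end{equation}
and let $u(g)$ be the maximizer. With $g$ standard Gaussian, set
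\begin{equation}\label{eq:cB}
\Psi=\EE h(g),\qquad c=\EE u(g),\qquad B=\EE[u(g)g^\top].
\end{equation}
The method moves toward $c$ and uses $B$ to update $A$. The number $\Psi$ is the potential in the analysis. The parameters are
\begin{equation}\label{eq:par}
\theta=\frac1{18\lambda\sqrt d},\qquad
J=\Big\lceil\frac{4\ln(1/\eps)+\lambda}{\theta}\Big\rceil,\qquad
\tau=\frac1J,\qquad \delta=2^{-\lambda}(1-\theta)^J,
\end{equation}
where $\lambda$ is the smallest integer with $\lambda\ge3$ and $2^\lambda\ge10^6d^2J^4$.

To \emph{screen} a point $w\in P$, we compute a point $(\tilde x,\tilde z)$ of the grid $(\delta/d)\mathbb Z^d$ within distance $\delta$ of $w$, and evaluate every $f_j(\tilde x)$. Index $j$ \emph{passes} if $f_j(\tilde x)-\tilde z\le2\delta$. Otherwise it is added to $\cW$.

A \emph{probe} consists of the two operations below. All its samples use the set $Q$ as it is when the probe begins. Each point $y+Au(g)$ is computed within distance $\delta/2$ by the ellipsoid method, which inquires only $f_0$ and the working set.
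\begin{enumerate}
\item Draw $4^\lambda$ independent pairs $(g,g')$ of independent standard Gaussian vectors. Return the sample mean $\hat c$ of $u(g)$. Also return $\hat B$, the symmetric part of the sample mean of $(u(g)-u(g'))g^\top$, plus $\frac{\tau}{2\sqrt d}I$.
\item Draw $3\lambda(\lambda+1)$ independent test points $\bar u$ and screen each $y+A\bar u$. To draw a test point, pick $i$ uniformly from $\{0,\ldots,\lambda\}$ and average $2^i$ independent copies of $u(g)$.
\end{enumerate}

\begin{algorithm}[ht]
\caption{Randomized constraint generation for \eqref{eq:p}}\label{alg}
\textbf{Initialization:} $y=y^1$, $A=I$, $\beta=\eps/11$, $\gamma=F(y)+1/\beta$; let $\cW$ be the random sample specified in Lemma \ref{lem:net}\;
\While{fewer than $J$ steps have been taken}{
Probe to get $\hat c'$; then probe again to get $\hat c$ and $\hat B$\;
\If{$\|\hat c-\hat c'\|\le\lambda\sqrt d$}{
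Let $S=s\hat B$, where $s=\min\{\theta/(16\lambda),\,1/(6\lambda\|\hat B\|_F)\}$\;
Take a \emph{step}: replace $(y,A,\beta)$ by
$\big(y+\theta A\hat c,\ (1-\theta)A(I-S)^{-1},\ \beta/(1-\theta)\big)$\;
Replace $\gamma$ by $\min\{\gamma,F(y)+1/\beta\}$\;}}
Return the projection onto $X$ of the first $n$ coordinates of $y$\;
\end{algorithm}

\subsection{Motivating examples}

\textbf{Robust optimization by sampling.} The scenario approach \cite{cc} replaces an uncertain constraint by $M$ sampled copies. When the allowed risk is small, $M$ is far larger than $n$, and all the copies must be enforced.

\textbf{Two-stage programs.} A first-stage decision $x$ must leave each of $M$ scenarios feasible. Let $f_j(x)$ be the least second-stage infeasibility in scenario $j$. One inquiry then requires solving a second-stage problem, so the number of inquiries is the natural cost.

\subsection{Existing methods}
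We compare the known approaches by their total number of inquiries.

\textbf{Constraint sampling.} Xu's primal-dual stochastic gradient method \cite{xu} has rate $O(1/\sqrt k)$ after $k$ iterations, in objective error and in \emph{average} constraint violation. It assumes a KKT point, and Xu notes that the maximum violation can be $M$ times larger. Random projection and random subgradient methods \cite{wb,nn} have sublinear rates under regularity conditions on the constraints.

\textbf{Dimension-free acceleration.} Carmon, Jambulapati, Jin and Sidford \cite{ball} and Asi et al.\ \cite{asi} minimize the maximum of $M$ Lipschitz convex functions with $\tilde O(M\eps^{-2/3}+\eps^{-2})$ inquiries. A matching lower bound holds in sufficiently high dimension \cite{ball}. For smooth functions the leading term improves to $M\eps^{-1/3}$ \cite{game}. These bounds are polynomial in $1/\eps$.

\textbf{Cutting planes and Clarkson's method.} Cutting-plane methods use $O(Mn\log(1/\eps))$ inquiries \cite{ny}. Clarkson's sampling method \cite{clarkson} checks all constraints $O(n)$ times and otherwise works on small subproblems; see also \cite{akz}. To our knowledge, $Mn$ was the best known leading term for general convex constraints at high accuracy.

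\textbf{Interior-point methods.} Lee and Sidford \cite{ls} obtain $\tilde O(\sqrt n)$ iterations for linear constraints, and Song and Zhang \cite{sz} extend their barrier to semidefinite programs. These methods build a barrier and its Hessian from the algebraic form of the constraints. The oracle in \eqref{eq:p} does not supply that form.

\textbf{Sources of our tools.} The working set of size about $\sqrt M$ and the use of a small basis are due to Clarkson \cite{clarkson}. The point $c$ is a Gaussian version of the functional Steiner point, whose stability is used in convex body chasing \cite{bklls,sellke}. Potentials like $\Psi$ occur in online learning \cite{alst}. Charging unsuccessful iterations to a potential follows the width reduction of \cite{ckmst}. In the lower bound, hiding a chain of constraints at random indices comes from \cite{ball}, and we use low-degree polynomials as in the designs of \cite{nw}.

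\subsection{Contributions}
\begin{itemize}
\item Theorem \ref{thm:upper} lowers the leading term from $Mn$ to $M\sqrt n\log(1/\eps)$, up to powers of $\log n$. Outside its working set, the method uses function values only. The key fact is that $O(\log^2n)$ averages of different lengths can test whether a convex constraint contains a suitable ellipsoid.
\item Theorem \ref{thm:lower} proves a lower bound that matches in $M$, $n$ and $\log(1/\eps)$, up to a factor $n^{o(1)}$. It holds for all randomized methods, with unlimited memory and free choice of the constraint to inquire.
\end{itemize}

\subsection{Notation and outline}
We write $[M]=\{1,\ldots,M\}$ and $[a]_\pm=\max(\pm a,0)$. The norm $\|\cdot\|$ is Euclidean for vectors and spectral for matrices, $\|\cdot\|_F$ is the Frobenius norm, and $\BB$ is the unit ball. Constants in $O(\cdot)$ and $\poly(\cdot)$ are absolute.

Section \ref{sec:ass} states the assumptions, section \ref{sec:up} analyzes the method, and section \ref{sec:low} proves the lower bound. Section \ref{sec:con} lists what remains open.

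\section{Technical assumptions}\label{sec:ass}
Let $n\ge2$ and $0<\eps\le1/2$. We make one assumption, whose constants are a choice of scale.

\begin{assumption}\label{ass}
The set $X\subseteq\BB$ is closed and convex, and projection onto it is available. Each $f_j$, $0\le j\le M$, is convex on $\RR^n$ and $1$-Lipschitz on $12\BB$. Problem \eqref{eq:p} is feasible.
\end{assumption}

If $f_0$ is an expectation of convex Lipschitz functions, it can first be replaced by a sample average. This costs no constraint inquiries.

Let $w^*$ minimize $F$ over $Y\cap K_1\cap\cdots\cap K_M$, and put $F^*=F(w^*)$.

\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item[(a)] We have $y^1+\BB\subseteq Y\cap K_j$ for all $j$, and $Y\subseteq y^1+9\BB$. The function $F$ is $(11/\eps)$-Lipschitz on $y^1+10\BB$.
\item[(b)] There is a set $\cB\subseteq[M]$ with $|\cB|\le d$ such that $\mu\|w-w^*\|^2\le F(w)-F^*$ for all $w\in Y\cap\bigcap_{j\in\cB}K_j$.
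\item[(c)] Every $(x,z)\in Y$ with $F(x,z)\le F^*$ has $z\le\eps/4$. If $\|(x,z)-w^*\|\le\eps/4$, then the projection of $x$ onto $X$ is an $\eps$-solution.
\end{enumerate}
\end{lemma}
\begin{proof}
Feasibility gives $f_j(x^1)\le2$ for $j\ge1$, and (a) follows from \eqref{eq:lift}.

The convex sets $\{w\in Y:F(w)<F^*\},K_1,\ldots,K_M$ have no common point. By Helly's theorem, some subfamily of at most $d+1$ of them has none. It includes the first set, since every $K_j$ contains $w^*$. Let $\cB$ index the others. Then $w^*$ minimizes $F$ subject to $Y$ and $\cB$ alone, and strong convexity gives (b).

Comparison with an optimal solution of \eqref{eq:p} gives $F^*\le f^*+\eps/4$. On $Y$ we have $f_0(x)\ge f^*-2-z$. So $F(x,z)\le F^*$ implies $(10/\eps-1)z\le9/4$, and hence $z\le\eps/4$. Thus the first block $x^*$ of $w^*$ has objective error, violations, and distance to $X$ at most $\eps/4$. The projection in (c) is within $\eps/2$ of $x^*$.
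\end{proof}

The set $\cB$ is used only in the analysis. By (b), it suffices to keep $y$ feasible for $Y$ and these at most $d$ constraints. For this reason our bounds contain no factor $\log M$.

\section{Complexity analysis of the method}\label{sec:up}

\subsection{Preliminary results}
The first lemma explains the test points. A single sample may exceed its mean only rarely. Nevertheless, an average of some dyadic length often exceeds it by a fixed fraction of the mean absolute deviation.

\begin{lemma}\label{lem:avg}
Let $V$ be a random variable with $\EE V=0$ and $|V|\le U$, where $U>0$. Put $m=\EE|V|$ and $\tau_0=4U2^{-\lambda/2}$. Let $V_i$ be the average of $2^i$ independent copies of $V$. Then
\[
\sum_{i=0}^{\lambda}\Prob\big(V_i>m/8-\tau_0\big)\ge\frac13 .
\]
\end{lemma}
\begin{proof}
If $m<\tau_0$, Chebyshev's inequality gives $\Prob(V_\lambda>-\tau_0/2)\ge3/4$, which suffices.

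Otherwise let $Z_i=V_i-m/8$, and let $Z_i'$ be an independent copy. Since $Z_{i+1}$ is distributed as $(Z_i+Z_i')/2$,
\[
\EE[Z_i]_+-\EE[Z_{i+1}]_+=\EE\min\{[Z_i]_+,[Z_i']_-\}
\le\Prob(Z_i>0)\,\EE[Z_i]_-\le\tfrac{5m}8\Prob(Z_i>0).
\]
Also $\EE[Z_0]_+\ge3m/8$ and $\EE[Z_\lambda]_+\le\frac12\EE|V_\lambda|\le\tau_0/8\le m/8$. Summing over $i<\lambda$ gives $\sum_i\Prob(Z_i>0)\ge2/5$.
\end{proof}

The next lemma collects the Gaussian estimates. It is proved in the appendix.

\begin{lemma}\label{lem:gauss}
Let $Q$ be a nonempty compact convex set of diameter at most $U$, let $\varphi$ be strongly convex, and let $\lambda\ge3$. The quantities in \eqref{eq:h} and \eqref{eq:cB} satisfy the following.
\begin{enumerate}
\item[(a)] $B$ is symmetric positive semidefinite. For every unit vector $a$,
$\|Ba\|\le\lambda\,\EE|\ip a{u(g)-c}|+2^{-\lambda}U$.
\item[(b)] If $\Psi_1$ and $c_1$ correspond to a nonempty closed convex subset of $Q$ and the same $\varphi$, then $\Psi_1\le\Psi$ and $\|c-c_1\|\le2\lambda(\Psi-\Psi_1)+2^{-\lambda}U$.
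\item[(c)] If $S\succeq0$ and $\|S\|_F\le1/(6\lambda)$, then
$\EE h((I-S)g)\le\Psi-\frac13\tr(SB)+2^{-\lambda}U\sqrt d$.
\end{enumerate}
\end{lemma}

The function $f_j(x)-z$ is $\sqrt2$-Lipschitz on $y^1+10\BB$. Hence screening a point $w$ has two properties:
\begin{equation}\label{eq:screen}
w\in K_j\ \Longrightarrow\ j\text{ passes}\ \Longrightarrow\ \dist(w,K_j)\le3\delta .
\end{equation}

\begin{lemma}\label{lem:net}
Let $\Gamma$ be the number of grid points in $y^1+10\BB$, so that $\ln\Gamma=O(d\log(d/\delta))$. Initialize $\cW$ with $\lceil\sqrt M\ln(100\Gamma)\rceil$ independent uniform indices. With probability at least $0.99$, no screening adds more than $\sqrt M$ indices.
\end{lemma}
\begin{proof}
Fix a grid point at which more than $\sqrt M$ indices do not pass. The initial sample misses all of them with probability at most $1/(100\Gamma)$. Take a union bound over the grid. By \eqref{eq:screen}, the initial sample passes every screening.
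\end{proof}

\subsection{Progress of one iteration}
Call a state \emph{regular} if at most $J$ steps have been taken, $w^*\in P$, and $\Psi+1\le\sqrt d\,J$. Put $U=3\sqrt d\,J$. In a regular state,
\begin{equation}\label{eq:reg}
-\Psi\le\varphi\le1\ \text{ on }Q,\qquad
\operatorname{diam}Q\le U,\qquad
\beta\big(F(y)-F^*\big)\le\Psi .
\end{equation}
Indeed, $\varphi\le1$ by the choice of $\gamma$. Taking expectations in $h(g)\ge\ip gu-\varphi(u)$ gives $\varphi(u)\ge-\Psi$, and at $w^*$ this is the third claim. For $u,u'\in Q$,
\[
\Psi+1\ge\EE\max\{\ip gu,\ip g{u'}\}=\|u-u'\|/\sqrt{2\pi},
\]
which gives the second claim. The choice of $\lambda$ also gives $2^{-\lambda}U\sqrt d\le\tau$ and $4U2^{-\lambda/2}\le\tau$.

For a closed convex set $K$, call $(a,b)$ \emph{valid for $K$} if $\|a\|=1$ and $\ip au\le b$ whenever $y+Au\in K$. Call a probe \emph{successful} if both of the following hold. First,
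\begin{equation}\label{eq:est}
\|\hat c-c\|\le\tau,\qquad \hat B\succeq B,\qquad\|\hat B-B\|_F\le\tau,\qquad
\varphi(\hat c)\le\tr B-\Psi+1 .
\end{equation}
Second, for $K=Y$, and for $K=K_j$ with $j\in\cB$ not newly added by this probe,
\begin{equation}\label{eq:cert}
\ip ac+\frac{\|Ba\|}{8\lambda}\le b+3\tau\quad\text{for all }(a,b)\text{ valid for }K.
\end{equation}
Up to the tolerance, \eqref{eq:cert} says that $K$ contains the ellipsoid $c+\frac1{8\lambda}B\,\BB$ in local coordinates.

\begin{lemma}\label{lem:probe}
Suppose that all earlier probes were successful and the state is regular. Conditional on the past, the next probe is successful with probability at least $1-1/(100J)$.
\end{lemma}
\begin{proof}
All earlier steps had $0\preceq S\prec I$, so $\|A^{-1}\|\le(1-\theta)^{-J}$. Also $\beta F$ is $(1-\theta)^{-J}$-Lipschitz on $y^1+10\BB$. An error $\delta$ in $w$ therefore changes $u$ and $\varphi(u)$ by at most $2^{-\lambda}$.

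The variables $u(g)$, $(u(g)-u(g'))g^\top$ and $\varphi(u(g))$ have expectations $c$, $B$ and $\tr B-\Psi$. By \eqref{eq:reg}, each computed sample mean has mean squared error at most $(2U^2d+8d)4^{-\lambda}$, including numerical error. By Markov's inequality and the choice of $\lambda$, all three errors are at most $\tau/(2\sqrt d)$, except with probability $3/(1000J)$. This gives \eqref{eq:est}, where the last inequality uses the convexity of $\varphi$.

Before drawing the test points, suppose that \eqref{eq:cert} fails for a set $K$, and fix a violating pair $(a,b)$. Let $V=\ip a{u(g)-c}$. Lemma \ref{lem:gauss}(a) gives $\EE|V|/8\ge\|Ba\|/(8\lambda)-\tau$. By Lemma \ref{lem:avg}, each test point satisfies
\[
\ip a{\bar u}>\ip ac+\EE|V|/8-\tau>b+\tau
\]
with probability at least $1/(3(\lambda+1))$. This is impossible if $K\supseteq P$, so $K=K_j$ with $j\notin\cW$. For such a test point, $\dist(y+A\bar u,K_j)>\tau/\|A^{-1}\|\ge3\delta$, so $j$ is added by \eqref{eq:screen}. All test points miss this event with probability at most $e^{-\lambda}$. A union bound over $\cB$ completes the proof.
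\end{proof}

\begin{theorem}[one iteration]\label{thm:one}
Suppose that an iteration starts in a regular state and both its probes are successful. A superscript $+$ marks the values after the iteration.
\begin{enumerate}
\item[(a)] If no step is taken, then $\Psi$ decreases by at least $\sqrt d/4$.
\item[(b)] If a step is taken, then $\Psi$ increases by at most $\frac79\sqrt d$.
\item[(c)] Suppose that a step is taken. Let $K=Y$, or $K=K_j$ with $j\in\cB$, and let $y+\sigma A\BB\subseteq K$ with $0\le\sigma\le1$. Put $\sigma^+=\sigma-10\theta\tau$, and subtract a further $1/2$ if the second probe added $j$. If $\sigma^+\ge0$, then $y^++\sigma^+A^+\BB\subseteq K$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Psi',c'$ belong to the first probe, and let $h,\Psi,c,B$ belong to the second. Shrinking $P$ cannot increase the potential.

(a) We have $\|c-c'\|\ge\lambda\sqrt d-2\tau$. Lemma \ref{lem:gauss}(b) gives $2\lambda(\Psi'-\Psi)\ge\lambda\sqrt d-3\tau\ge\lambda\sqrt d/2$.

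(b) The new coordinates and objective are
\[
u^+=\frac{(I-S)(u-\theta\hat c)}{1-\theta},\qquad
\varphi^+(u^+)=\frac{\varphi(u)-\varphi(\theta\hat c)}{1-\theta}.
\]
Since $\varphi(0)=0$, convexity gives $\varphi(\theta\hat c)\le\theta\varphi(\hat c)$. By Lemma \ref{lem:gauss}(c) and \eqref{eq:est},
\[
(1-\theta)\Psi^+\le\EE h((I-S)g)+\theta\varphi(\hat c)
\le(1-\theta)\Psi+\theta\tr B-\tfrac13\tr(SB)+\theta+\tau .
\]
Let $r=\|\hat B\|_F$. Then $\tr B\le\sqrt d\,r$ and $\tr(SB)\ge sr^2-\tau$. The quantity $\theta\sqrt d\,r-sr^2/3$ is zero if $s=1/(6\lambda r)$. If $s=\theta/(16\lambda)$, its maximum over $r$ is $12\theta\lambda d$. As $\tau\le\theta$,
\[
\Psi^+-\Psi\le\frac{\theta(12\lambda d+3)}{1-\theta}\le14\theta\lambda d=\tfrac79\sqrt d .
\]

(c) Let $(a,b)$ be valid for $K$ in the old coordinates, so that $b\ge\sigma$. Put $\omega=(1-\theta)\|(I-S)^{-1}a\|$. We must show $b-\theta\ip a{\hat c}\ge\sigma^+\omega$. Since $1/2\le\omega\le1-\theta+2\|Sa\|$,
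\begin{equation}\label{eq:slack}
b-\theta\ip a{\hat c}-\sigma\omega\ge\theta\big(b-\ip a{\hat c}\big)-2\|Sa\| .
\end{equation}
Suppose that the second probe did not add this constraint. Then \eqref{eq:est} and \eqref{eq:cert} give
\[
b-\ip a{\hat c}\ge\frac{\|Ba\|}{8\lambda}-4\tau,\qquad
2\|Sa\|\le\frac{\theta(\|Ba\|+\tau)}{8\lambda}.
\]
So the right side of \eqref{eq:slack} is at least $-5\theta\tau$.

If the second probe added the constraint, the first did not. Then \eqref{eq:cert} for the first probe gives $\ip a{\hat c}\le b+4\tau+\lambda\sqrt d$. The right side of \eqref{eq:slack} is now at least $-4\theta\tau-\frac1{18}-\frac1{3\lambda}\ge-5\theta\tau-\frac14$. In both cases, $\omega\ge1/2$ gives the claim.
\end{proof}

\subsection{Oracle complexity}

\begin{theorem}[upper bound]\label{thm:upper}
Under Assumption \ref{ass}, an $\eps$-solution of \eqref{eq:p} can be found with probability at least $2/3$ using
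\[
O\Big(M\min\big\{\sqrt n\,\log^3n\,\log(n/\eps),\ n\big\}\Big)+\poly\big(n,\log(1/\eps)\big)
\]
inquiries. A bound of the same form holds for the remaining work, counting an arithmetic operation, a random draw, or a projection onto $X$ as one operation.
\end{theorem}
\begin{proof}
First let $\ln(1/\eps)\le\sqrt n$, and run Algorithm \ref{alg}. Then $\lambda=O(\log n)$ and $J=O(\sqrt n\log n\log(n/\eps))$.

\emph{Correctness.} We show by induction that, as long as the probes are successful, the state is regular and $y$ lies in $Y\cap\bigcap_{j\in\cB}K_j$.

By Lemma \ref{lem:lift}(a), each of these sets starts with $\sigma=1$ in Theorem \ref{thm:one}(c). An index is added at most once, so over $J$ steps $\sigma$ decreases by at most $10\theta+1/2<1$. Thus $y$ stays in the sets. Lemma \ref{lem:lift}(b) then gives $F(y)\ge F^*$, so $\gamma\ge F^*+1/\beta$ and $w^*\in P$. Initially $\Psi\le9\sqrt d+9\le9d$. Theorem \ref{thm:one} and $J\ge18\lambda^2\sqrt d$ give
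\[
\Psi+1\le9d+1+\tfrac79\sqrt d\,J\le\sqrt d\,J ,
\]
which completes the induction.

By \eqref{eq:reg}, $\Psi\ge0$. So Theorem \ref{thm:one}(a) allows at most $4J$ iterations without a step, and there are at most $10J$ probes. By Lemma \ref{lem:probe}, all are successful with probability at least $0.9$. At the end $\beta\ge e^\lambda/(11\eps^3)$, and therefore
\[
\mu\|y-w^*\|^2\le F(y)-F^*\le\Psi/\beta\le11\sqrt d\,Je^{-\lambda}\eps^3\le\mu\eps^2/16 .
\]
By Lemma \ref{lem:lift}(c), the output is an $\eps$-solution.

\emph{Cost.} There are $O(J\lambda^2)$ screenings, each making $M$ inquiries. This gives the leading term.

The method also solves $\poly(n)$ problems of the form \eqref{eq:h}. In the variable $w$, their feasible set $P$ lies in $y^1+9\BB$. It contains the ball $(1-r)w^*+r(y^1+\BB)$ with $r=(1-\theta)^J/10$. Their objectives are strongly concave with modulus at least $\mu\eps/11$, and are $(1+\|g\|)(1-\theta)^{-J}$-Lipschitz. With probability at least $0.99$, every sampled $g$ has norm at most $2^\lambda$.

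Recall the guarantee of the ellipsoid method \cite{ny}. If a convex body contains a ball of radius $r$ and lies in a known ball of radius $R$, and the objective varies on it by at most $\Delta$, then $O(d^2\log(R\Delta/(r\eps')))$ iterations give a feasible point with objective error at most $\eps'$. By strong concavity, $\poly(n,\log(1/\eps))$ iterations therefore reach distance $\delta/2$ from the maximizer.

Each of these iterations inquires only $f_0$ and $\cW$. By Lemma \ref{lem:net}, the total cost is at most $\sqrt M\,\Pi$ for a polynomial $\Pi$ in $n$ and $\log(1/\eps)$. Finally, $\sqrt M\,\Pi\le M+\Pi^2$. We abort any run that exceeds the resulting budget.

\emph{Very high accuracy.} If $\ln(1/\eps)>\sqrt n$, or if $n$ is the smaller term in the minimum, use Clarkson's iteration instead. Set $\delta=10^{-7}\eps^4$ and $\gamma=\infty$, and initialize $\cW$ by Lemma \ref{lem:net}. For $d+1$ rounds, screen the minimizer $w_P$ of $F$ on $P$.

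In some round no index of $\cB$ is added. Raising the last coordinate of $w_P$ by $4\delta$ then satisfies all constraints in $\cB$, and it stays in $Y$ by Lemma \ref{lem:lift}(c). So $F^*-F(w_P)\le44\delta/\eps$ in that round and all later ones. Strong convexity on $P$ gives $\mu\|w_P-w^*\|^2\le44\delta/\eps$. Hence the last computed point is within $\eps/4$ of $w^*$, and Lemma \ref{lem:lift}(c) applies. The subproblems are counted as before.
\end{proof}

\begin{remark}
Suppose that the functions are convex quadratics, normalized as in Assumption \ref{ass}, with $Z\ge M$ nonzero coefficients in total. A screening costs $O(Z)$ operations. The method then solves the problem in $O(Z\sqrt n\log^3n\log(n/\eps))+\poly(n,\log(1/\eps))$ operations.
\end{remark}

\section{Lower complexity bound}\label{sec:low}
We encode a long random word in a point of $\RR^n$. Each symbol is enforced by one constraint, placed at a random index. That constraint is indistinguishable from the others until the preceding symbol is known, so each symbol costs $\Omega(M)$ inquiries. The main task is to encode $n^{1/2-o(1)}$ symbols while amplifying errors only polynomially.

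The notation in this section is local, and $n$ is sufficiently large.

\subsection{Encoding a word}
Let $\ell=\lceil\sqrt{\ln n}\rceil$, $h=10\ell$, and $Z=\big(\sqrt n/(4(3h)^\ell)\big)^{1/(\ell+1)}$. Choose primes $b\in[Z/2,Z]$ and $q\in[b(3h)^\ell,2b(3h)^\ell]$. Put $T=b^\ell$, $W=n^3$ and $G=5\cdot3^\ell$. Then
\begin{equation}\label{eq:lpar}
T=n^{1/2-o(1)},\qquad 4T^2q^2\le n,\qquad b^{h+1}\ge W,\qquad b>h,\qquad G\le q/2 .
\end{equation}
Assign to the symbols $r\in[W]$ distinct polynomials $\pi_r$ over $\FF_b$ and distinct polynomials $\pi'_r$ over $\FF_q$, all of degree at most $h$. Two different polynomials in either family agree at no more than $h$ points.

Take the complete $b$-ary tree of depth $\ell$. Write $vi$, $0\le i<b$, for the children of $v$. Number the leaves $0,\ldots,T-1$ from left to right, and let $t(v)$ be the number of the first leaf under $v$. Let $v^+$ be the last leaf under $v$, and let $v^-$ be the leaf numbered $t(v)-1$.

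A word $p=(p_0,\ldots,p_{T-1})\in[W]^T$ gives each node an \emph{address}. The root has the empty address, and
\[
\alpha_p(vi)=\big(\alpha_p(v),\ \pi_{p_{t(v)}}(i)\big).
\]
Introduce a coordinate $(v,\alpha)$ for each node $v$ of depth $k$ and each $\alpha\in\FF_b^k$. For leaves, also introduce coordinates $(v,\alpha,i,r)$ with $i,r\in\FF_q$. There are $D\le2T^2q^2$ coordinates. Let $e(p)\in\{0,1\}^D$ have ones exactly at
\[
(v,\alpha_p(v))\ \text{ for all }v,\qquad
\big(v,\alpha_p(v),i,\pi'_{p_{t(v)}}(i)\big)\ \text{ for leaves }v\text{ and }i\in\FF_q .
\]
The map $e$ is injective. All its values have the same number of ones, which is at most $2Tq$.

Fix a word $p^*$, and let $\delta_k=(3h)^{1-k}/b$. For each node $v$ of depth $k\ge1$ we define linear forms $m_v,I_v,O_v$ on $\RR^D$, related by
\begin{equation}\label{eq:O}
O_v=(1+\delta_k)I_v-\delta_km_v .
\end{equation}
The form $m_v$ is the coordinate $(v,\alpha_{p^*}(v))$. For a leaf, $I_v$ is the average of the $q$ coordinates $(v,\alpha,i,r)$ at which $e(p^*)$ equals one. For an internal node, with $\delta=\delta_{k+1}$,
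\begin{equation}\label{eq:rec}
O_v=(1+\delta)^bI_{v0}-\sum_{i=0}^{b-1}\delta(1+\delta)^{b-1-i}m_{vi}.
\end{equation}
When $t(v)=0$, we read $O_{v^-}$ as the constant $1$.

Each form involves only the support of $e(p^*)$, and its coefficients sum to one. We have $(1+\delta_k)^b\le3$, and $I_v$ is a convex combination of $O_v$ and $m_v$. Induction from the leaves therefore bounds the absolute sum of the coefficients of each form by $4\cdot3^{\ell-k}-1\le G$.

\begin{lemma}\label{lem:comp}
For any word $p$, the following hold at $e(p)$. We have $I_v\ge0$, and $I_v=1$ if $p$ and $p^*$ agree up to position $t(v)$. For a leaf $v$, we have $O_v\le1$, and $O_v\le0$ if $p_{t(v)}\ne p^*_{t(v)}$.
\end{lemma}
\begin{proof}
If the two addresses of $v$ differ, all coordinates involved vanish. If both the addresses and the symbols at $t(v)$ agree, all of them equal one.

In the remaining case $m_v=1$ and the symbols differ. For a leaf, $0\le I_v\le h/q$, so $O_v\le2h/q-\delta_\ell\le0$. For an internal node, at most $h$ of the $m_{vi}$ are nonzero, and $I_{v0}\ge0$ by induction. Thus $O_v\ge-3h\delta_{k+1}=-\delta_k$, and \eqref{eq:O} gives $I_v\ge0$.
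\end{proof}

\begin{lemma}\label{lem:sound}
Let $\tau\ge0$. Suppose that a point of $\RR^D$ satisfies $I_v\ge O_{v^-}-\tau$ and $m_v\le1+\tau$ for all nonroot nodes $v$. Then $O_u\ge1-GT\tau$ for every leaf $u$.
\end{lemma}
\begin{proof}
Let $\tau_k=(3b)^{\ell-k}\tau$. We first show that every node $v$ of depth $k\ge1$ satisfies
\begin{equation}\label{eq:sub}
O_{v^+}\ge O_v-\tau_k+\tau .
\end{equation}
This is trivial for leaves. For an internal node, induction gives $I_{v(i+1)}\ge O_{vi}-\tau_{k+1}$. With $\delta=\delta_{k+1}$, it follows that
\[
O_{v(i+1)}\ge(1+\delta)(O_{vi}-\tau_{k+1})-\delta m_{v(i+1)} .
\]
Iterating and using \eqref{eq:rec} gives $O_{v(b-1)}\ge O_v-3(b-1)\tau_{k+1}$. Applying \eqref{eq:sub} to the last child proves it for $v$.

By \eqref{eq:O}, $1-O_v=(1+\delta_k)(1-I_v)+\delta_k(m_v-1)$. Together with \eqref{eq:sub}, this yields
\[
1-O_{v^+}\le(1+\delta_k)\big(1-O_{v^-}+2\tau_k\big).
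\]
Partition the leaves up to $u$ into consecutive complete subtrees, with at most $b$ roots at each depth $1,\ldots,\ell$. Apply the last inequality along them. The claim follows from $\prod_k(1+\delta_k)^b\le e^{3/2}<5$ and $2b\sum_k\tau_k\le3^\ell T\tau$.
\end{proof}

\subsection{Repeating the encoding at smaller scales}
Since $e(p)$ is sparse, further words fit in the unused coordinates. Let $1\le N\le T$, $H=NT$, and $\eta=1/n$. Split a word $p\in[W]^H$ into blocks $p^0,\ldots,p^{N-1}$ of length $T$, and set
\[
\Phi(p)=\sum_{i=0}^{N-1}\eta^iE_i(p)\,e(p^i)\in[0,1]^n .
\]
Here $E_i(p)$ maps the $D$ coordinates, in order, to the first $D$ coordinates of $\RR^n$ outside the supports of the earlier terms. By \eqref{eq:lpar} there is enough room. The terms have disjoint supports, and $E_i(p)$ depends only on the blocks before $i$. Looking at the first block in which two words differ gives
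\begin{equation}\label{eq:sep}
\|\Phi(p)-\Phi(p')\|_\infty\ge\eta^{N-1}(1-\eta)>2\eta^N\qquad(p\ne p').
\end{equation}

Let $C$ be the convex hull of all points $\Phi(p)$. Fix $p^*\in[W]^H$. For $0\le t<H$, let $R_t$ be the set of words with $p_{t-1}=p^*_{t-1}$ that differ from $p^*$ somewhere in positions $0,\ldots,t$. For $t=0$, the condition $p_{-1}=p^*_{-1}$ is always true. Define
\[
C_t=\big\{\EE_{p\sim\nu}\Phi(p):\ \nu\text{ is a distribution with }
\nu(R_t)\le\eta\,\nu\{p_{t-1}\ne p^*_{t-1}\}\big\}.
\]
This polytope contains $\Phi(p^*)$ and depends only on $p^*_0,\ldots,p^*_t$.

\begin{proposition}\label{prop:decode}
If $\dist(x,C_t)\le n^{-2N}$ for every $t$, then $\|x-\Phi(p^*)\|_\infty\le\eta^N$. In particular, $x$ determines $p^*$.
\end{proposition}
\begin{proof}
For each $t$, choose a distribution $\nu_t$ allowed in $C_t$ whose mean is within $n^{-2N}$ of $x$. Let $\iota(p)$ be the first block in which $p$ differs from $p^*$, with $\iota(p^*)=N$. Put
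\[
a_i=\eta^i\max_t\nu_t\{\iota(p)=i\},\qquad
s_i=n^{-2N}+\sum_{j<i}a_j,\qquad
\rho_i=\eta^{-i}(s_i+\eta a_i).
\]
Fix a block $i$, and use the forms of the preceding subsection for the word $(p^*)^i$. Let $\tilde p=p^i$ if $\iota(p)=i$, and $\tilde p=(p^*)^i$ otherwise. Define
\[
y=\eta^{-i}E_i(p^*)^\top x,\qquad z_t=\EE_{p\sim\nu_t}e(\tilde p).
\]
Compare $\eta^{-i}E_i(p^*)^\top\Phi(p)$ with $e(\tilde p)$ on the support of $e((p^*)^i)$. They agree if $\iota(p)>i$. Their coordinates differ by at most $\eta$ if $\iota(p)=i$, and by at most $\eta^{j-i}$ if $\iota(p)=j<i$. So on this support, the coordinates of $y$ and of every $z_t$ differ by at most $\rho_i$.

Take a nonroot node $v$ and let $t=iT+t(v)$. Suppose that $p\notin R_t$ and $\iota(p)=i$. Then either $p$ agrees with $p^*$ up to position $t$, or $t(v)>0$ and $p_{t-1}\ne p^*_{t-1}$. In both cases Lemma \ref{lem:comp} gives $I_v-O_{v^-}\ge0$ at $e(\tilde p)$. This difference is zero if $\iota(p)\ne i$, and it is always at least $-1$. Therefore
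\[
(I_v-O_{v^-})(z_t)\ge-\nu_t(R_t)\ge-\eta\sum_{j\le i}\eta^{-j}a_j\ge-\rho_i .
\]
Also $m_v(z_t)\le1$. Thus $y$ satisfies the hypotheses of Lemma \ref{lem:sound} with $\tau=3G\rho_i$. It follows that $1-O_u(z_t)\le4G^2T\rho_i$ for all leaves $u$ and all $t$.

On the other hand, Lemma \ref{lem:comp} gives $\sum_u(1-O_u(z_t))\ge\nu_t\{\iota(p)=i\}$. By \eqref{eq:lpar},
\[
a_i\le4G^2T^2(s_i+\eta a_i)\le\tfrac n4s_i+\tfrac14a_i .
\]
Hence $s_{i+1}\le ns_i$, and $s_N\le n^{-N}$. Finally $\|x-\Phi(p^*)\|_\infty\le s_N$, and \eqref{eq:sep} gives uniqueness.
\end{proof}

\subsection{The number of inquiries}

\begin{theorem}[lower bound]\label{thm:lower}
Let $n$ be sufficiently large, $M\ge80$, and $\eps\le n^{-3}$. Suppose that a randomized method finds an $\eps$-solution with probability at least $2/3$ on every instance satisfying Assumption \ref{ass}. Then its worst-case number of inquiries is at least
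\[
M\,n^{-o(1)}\min\{\sqrt n\log(1/\eps),\ n\},
\]
where the $o(1)$ depends only on $n$. This holds even if $f_0=0$ and an inquiry $(j,x)$ also returns the projection of $x$ onto $\{f_j\le0\}$.
\end{theorem}
\begin{proof}
Take $N=\min\{T,\lfloor\ln(1/\eps)/(3\ln n)\rfloor\}$. Then $H=NT\le n$ and $H\ge n^{-o(1)}\min\{\sqrt n\log(1/\eps),n\}$. Draw the symbols $p_t^*\in[W]$ and indices $j_t\in[M]$, $0\le t<H$, independently and uniformly. Let $X=\BB$, $f_0=0$, and
\[
f_j(x)=n^{-1/2}\dist\Big(\sqrt n\,x,\ C\cap\bigcap_{t:\,j_t=j}C_t\Big).
\]
This instance satisfies Assumption \ref{ass}. Since $\sqrt n\,\eps\le n^{-2N}$, every $\eps$-solution determines $p^*$ by Proposition \ref{prop:decode}. The oracle returns the projection onto the set above. This determines the value and the least-norm subgradient of $f_j$.

Suppose that the method makes at most $MH/80$ inquiries, and fix its random choices. We run it against a simulated oracle with a counter $r$, initially zero. Given $(j,x)$, the simulation increases $r$ for as long as $r<H$ and $j_r=j$. It then returns the projection $y$ of $\sqrt n\,x$ onto $C\cap\bigcap_{t<r:\,j_t=j}C_t$. Conditional on the simulated history, the symbols $p_t^*$ with $t\ge r$ and the indices $j_t$ with $t>r$ are independent and uniform.

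\emph{The simulation is usually exact.} Fix for each $y\in C$ a distribution $\nu_y$ on words such that $y=\EE_{\nu_y}\Phi(p)$. For $t\ge1$, we have $y\in C_t$ whenever $\nu_y\{p_{t-1}=p^*_{t-1}\}\le\eta/2$. At most $2n$ values of $p^*_{t-1}$ violate this condition.

A simulated answer is correct unless some $t>r$ has $j_t=j$ and $y\notin C_t$. This has probability at most $2nH/(MW)$ per inquiry. So the probability of any wrong answer is at most $nH^2/(40W)\le1/40$.

\emph{The counter usually stays below $H$.} When the counter reaches $t$, the index $j_t$ is uniform. It is found within $M/20$ comparisons with probability at most $1/20$. By Markov's inequality, with probability at least $9/10$, fewer than $H/2$ indices are found that quickly. Reaching $r=H$ then needs more than $MH/40$ comparisons. But the simulation makes at most $MH/80+H\le MH/40$ comparisons.

If $r<H$ at the end, then $p^*_{H-1}$ is still uniform. The output therefore determines it correctly with probability at most $1/W$. The overall success probability is at most $1/40+1/10+1/W<2/3$. Averaging over the method's random choices gives a contradiction.
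\end{proof}

\section{Conclusions}\label{sec:con}
For $\eps\le n^{-3}$ and $M$ above a fixed polynomial in $n$ and $\log(1/\eps)$, the randomized oracle complexity of \eqref{eq:p} is
\[
M\,n^{\pm o(1)}\min\{\sqrt n\log(1/\eps),\ n\}.
\]
Two gaps remain. One is the factor $n^{o(1)}$. The other is the additive polynomial in Theorem \ref{thm:upper}, whose degree is large in our analysis. The method is therefore a complexity result, and we have not tested it numerically. It is open whether the additive term can be lowered to $\tilde O(n\log(1/\eps))$.

\appendix
\section{Proof of Lemma \ref{lem:gauss}}
Since $\varphi$ is strongly convex, $h$ is convex with Lipschitz gradient $\nabla h(g)=u(g)\in Q$. Gaussian integration by parts gives $c=\EE[h(g)g]$ and $B=\EE\nabla^2h(g)\succeq0$. For a standard normal variable $Z$ and $\lambda\ge3$,
\begin{equation}\label{eq:tail}
\big(\EE[\,|Z|-\lambda]_+^2\big)^{1/2}\le e^{-\lambda^2/4}\le2^{-\lambda}.
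\end{equation}

(a) Let $V=\ip a{u(g)-c}$. Then $|V|\le U$, and $Ba=\EE[Vg]$ by symmetry of $B$. For any unit vector $e$,
\[
\EE[V\ip ge]\le\lambda\EE|V|+U\,\EE[\,|\ip ge|-\lambda]_+ .
\]
Now apply \eqref{eq:tail}.

(b) Let $\Delta\ge0$ be the difference of the two functions \eqref{eq:h}. It is $U$-Lipschitz, so its variance is at most $U^2$ by the Gaussian Poincar\'e inequality. For any unit vector $e$, the Cauchy--Schwarz inequality and \eqref{eq:tail} give
\[
\ip{c-c_1}e=\EE[\Delta(g)\ip ge]\le\lambda\EE\Delta+2^{-\lambda}(\EE\Delta+U).
\]
Since $\EE\Delta=\Psi-\Psi_1$, the claim follows.

(c) Rotate so that $S=\operatorname{diag}(s_i)$. Define
\[
\kappa_i=(1-s_i)^{-2}-1\le3s_i,\qquad
q(g)=\sum_is_i\,\partial_{ii}h(g)\ge0,\qquad
r(g)=\prod_i(1+\kappa_i)^{1/2}e^{-\kappa_ig_i^2/2}.
\]
Here $r$ is the density of $(I-S)g$ relative to that of $g$, and $\EE q=\tr(SB)$. The function $\psi(t)=\EE h((I-tS)g)$ is convex. Integration by parts gives
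\[
\psi(1)-\psi(0)\le\psi'(1)=-\sum_is_i(1-s_i)\,\EE\,\partial_{ii}h((I-S)g)\le-\tfrac23\EE[qr].
\]
Every $r>0$ satisfies $2r\ge1-(2r)^{-\lambda}$. Hence
\begin{equation}\label{eq:last}
\psi(1)\le\Psi-\tfrac13\tr(SB)+\tfrac13\,2^{-\lambda}\,\EE[qr^{-\lambda}].
\end{equation}
We have $\lambda\kappa_i\le1/2$. Thus $\EE[qr^{-\lambda}]=\Lambda\,\EE q(\tilde g)$, where the $\tilde g_i$ are independent centered Gaussians with variances $(1-\lambda\kappa_i)^{-1}$, and
\[
\Lambda=\prod_i(1+\kappa_i)^{-\lambda/2}(1-\lambda\kappa_i)^{-1/2}
\le\exp\Big(\lambda^2\sum_i\kappa_i^2\Big)\le e^{1/4}.
\]
A final integration by parts gives
$\EE\,\partial_{ii}h(\tilde g)=(1-\lambda\kappa_i)\,\EE[\tilde g_i(u_i(\tilde g)-c_i)]\le U$.
So $\EE[qr^{-\lambda}]\le2U\sum_is_i\le2U\sqrt d$, and \eqref{eq:last} proves (c). \qed

\end{document}
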